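\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
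\newcommand{\fC}{\mathfrak C}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Sing}{Sing}

\title[Simultaneous resolution and boundedness]
{Simultaneous resolution for surface singularities.\\
Dimension formulae and boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider those deformations of an arbitrary complex normal surface singularity which admit a simultaneous resolution. The main result is a boundedness theorem: every singularity deforms, with constant geometric genus and Hilbert--Samuel function, to a singularity whose resolution graph lies in a finite list. The list depends only on the genus and the multiplicity.

The main tool is a topological formula for the codimension of the locus where given cycles stay effective when the resolution is deformed. It holds for every analytic structure, and it yields a lattice criterion for the existence of adjacencies. For the generic analytic structure of Nagy and N\'emethi \cite{NN} it decides whether the topology can change while a point of the same arithmetic genus survives.

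The results extend to all genera theorems of Artin, Laufer, Wahl and Karras on rational and minimally elliptic singularities.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intr}

\subsection{}
Nagy and N\'emethi \cite{NN} deform the resolution of a normal surface singularity while keeping its graph fixed. They show that, for a rational homology sphere link, the geometric genus of the generic analytic structure is given by a minimum of the Riemann--Roch function. Here we let the graph vary too, and we ask how far a given singularity can be simplified by deformation. For rational singularities the answer is classical: they are smoothable \cite{A74}, and they deform with constant multiplicity to cones over rational normal curves \cite{Ka83}. We give an answer with no restriction on the genus, the link or the analytic type.

We first fix some notation. Let $(X,o)$ be a normal surface singularity with geometric genus $p_g$, multiplicity $e$ and embedding dimension $n$. Let $\tX\to X$ be a resolution, not necessarily good, with irreducible exceptional curves $\{E_v\}_{v\in\cV}$, lattice $L$ and anticanonical cycle $Z_K$. Set
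$$\chi(l):=-(l,l-Z_K)/2,\qquad p_a(l):=1-\chi(l),\qquad
\kappa(l):=\chi(-l)=p_a(l)-l^2-1 .$$
The arithmetic genus $p_a(X,o):=1-\min_{l>0}\chi(l)$ is a topological lower bound for $p_g$ \cite{Wa70}. For rational homology sphere links the generic analytic structure attains it \cite[Theorem A(c)]{NN}.

The cohomological formulae of \cite{NN} involve $\chi(l)$, whereas deformations are controlled by $\chi(-l)$. Put $\kappa(\tX):=\sum_v\kappa(E_v)$, and write $\kappa(X,o)$ for its value on the minimal resolution. This number measures the topological complexity: only finitely many topological types have $\kappa(X,o)\leq N$ (Lemma \ref{lem:finite}).

Let $\{\tX_q\}_{q\in Q}$ be Laufer's versal deformation of $\tX$, and let $X_q$ be the contraction of all compact curves of $\tX_q$, cf.\ \ref{ss:Laufer}. By a {\it simultaneous deformation} of $(X,o)$ we mean a flat one--parameter deformation $\{X_t\}_t$ obtained by blowing down a deformation of some resolution.

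\vspace{2mm}

\noindent {\bf Theorem A.}
{\em Let $(X,o)$ be any normal surface singularity.\\
(a) It has a simultaneous deformation such that for $t\neq0$
$$\sum_{y\in\Sing X_t}\kappa(X_t,y)\ \leq\ n\,p_g .$$
(b) It has a simultaneous deformation with a section $y_t$, such that for $t\neq 0$ the germ $(X_t,y_t)$ has geometric genus $p_g$, multiplicity $e$, and
$$\kappa(X_t,y_t)\ \leq\ e-1+2n\,p_g .$$
(c) There is a finite set of resolution graphs, depending only on $p_g$ and $e$, with the following property. The singularity $(X,o)$ has a simultaneous deformation with a section $y_t$, along which the geometric genus and the Hilbert--Samuel function are constant, and such that the minimal good resolution graph of $(X_t,y_t)$ lies in this set for $t\neq0$.\\
(d) Over each irreducible component of the reduced versal base space of $(X,o)$, all singular points $(Y,y)$ of the general fibre satisfy $\kappa(Y,y)\leq\edim(Y,y)\cdot p_g(Y,y)$.

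\vspace{1mm}

Assume in addition that $p_g=p_a(X,o)=p\geq1$, and set $\cM:=\{W\in L_{>0}:\chi(W)=1-p\}$.\\
(e) The set $R^\circ$ of those $q\in Q$ for which $X_q$ has a point with $p_g=p_a=p$ is analytic, and its codimension is topological:
$$\codim R^\circ=\gamma_{\cM}:=\min\Big\{\sum_j\chi(-C_j)\Big\}.$$
The minimum runs over the finite sets $\{C_j\}\subset L_{>0}$ with $\chi(C_j)\leq 1$ and $(C_i,C_j)\geq0$ for $i\neq j$, such that some element of $\cM$ is a non--negative integral combination of the $C_j$.\\
(f) Let $\tX$ be the minimal good resolution. If $\gamma_{\cM}<\kappa(\tX)$, then $(X,o)$ deforms to a singularity with $p_g=p_a=p$ and a different minimal good graph. Otherwise $\gamma_{\cM}=\kappa(\tX)$, and for the generic analytic structure every deformation of $\tX$ which retains a point of arithmetic genus $p$ preserves the graph.\\
(g) If $p\leq2$, then $(X,o)$ has a simultaneous deformation to a singularity resolved by one smooth curve of genus $p$. This fails for $p=3$.
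}

\vspace{2mm}

For $p_g=0$ parts (a) and (d) recover the smoothability of rational singularities. The bound in (a) is attained by the simple elliptic singularities of degree at least three.

\subsection{The loci of effective cycles}\label{ss:loci}
The lattices $H_2(\tX_q,\Z)$ are all identified with $L$. Let $\cC_q\subset L$ be the set of classes of the irreducible compact curves of $\tX_q$. For a finite set $\cC\subset L$ write $\N\cC$ for the monoid it generates, and put $\kappa(\cC):=\sum_{C\in\cC}\kappa(C)$. For a finite set $\cD\subset L_{>0}$ our main object is
$$B_{\cD}:=\{q\in Q:\ \cD\subset\N\cC_q\},$$
the locus where all members of $\cD$ stay effective.

A finite set $\cC\subset L_{>0}$ is a {\it configuration} if $\chi(C)\leq1$ for all $C\in\cC$, and $(C,C')\geq0$ for distinct $C,C'\in\cC$. Set
$$\gamma(\cD):=\min\{\kappa(\cC):\ \cC\ \text{is a configuration and}\ \cD\subset\N\cC\}.$$
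A configuration $\cD$ is {\it tight} if $\kappa(\cC)>\kappa(\cD)$ for every configuration $\cC\neq\cD$ with $\cD\subset\N\cC$. There are only finitely many configurations, so these notions are computable from the graph. A cycle $D>0$ is {\it numerically connected} if $(l,D-l)\geq1$ whenever $0<l<D$.

\vspace{2mm}

\noindent {\bf Theorem B.}
{\em Let $\tX$ be any resolution, with any analytic structure.

\vspace{1mm}

\noindent (I) For every finite $\cD\subset L_{>0}$ the germ $B_{\cD}$ is analytic, and $\codim B_{\cD}=\gamma(\cD)$.

\vspace{1mm}

\noindent (II) For a configuration $\cD$ the following are equivalent:

(a) $\cD$ is tight;

(b) $\cC_q=\cD$ for all $q$ in a dense open subset of $B_{\cD}$.

\noindent In this case $B_{\cD}$ is a complete intersection, and over its general points the compact curves are smooth and have normal crossings.

\vspace{1mm}

\noindent (III) Let $D$ be a numerically connected cycle on the minimal resolution. If $p_a(D)\leq3$ then $\{D\}$ is tight. If $p_a(D)\leq 2$ then $B_{\{D\}}$ is normal, hence irreducible.}

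\vspace{2mm}

In particular, every tight configuration is realized by smooth curves in a small deformation of $\tX$, whatever the analytic structure of $\tX$ is.

\subsection{Discussion regarding earlier results}
For rational double points the loci $B_{\{D\}}$ with $\chi(D)=1$ are the root hyperplanes of Brieskorn's theory \cite{B71}. Laufer \cite{La79} and Wahl \cite{Wa79} studied the lifting of cycles for more general singularities. Their work describes all adjacencies on the Artin component of a rational singularity whose fundamental cycle is reduced outside the $(-2)$--curves; see the account in \cite{St}. This restriction makes the obstructions to deforming a non--reduced cycle vanish. Karras \cite{Ka83} deformed all rational and minimally elliptic singularities to cones of the same multiplicity. In these two cases his theorem is a sharper form of Theorem A(c), and we make no claim of novelty for the existence statements there.

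For higher genus a cone cannot be expected, cf.\ Example \ref{ex:star}(b), and the obstruction spaces are large. Our proofs do not compute the obstructions. They compare two estimates of dimension. The ingredients of these estimates, namely the role of $H^1(\cO_D(D))$ and the criterion for blowing down a deformation, come from \cite{La79,Ri76,Wa76,Wa79}. The shape of Theorem B(II) is modelled on Crawley-Boevey's criterion for moment maps of quivers \cite{CB01}. As far as we know, the boundedness theorem and the dimension formulae are new in this generality.

\subsection{The scope of the results}
We do not obtain a classification of all adjacencies. Tightness is sufficient for a configuration to occur, but it is not necessary, cf.\ Example \ref{ex:star}(c). For $p=1$ the set $R^\circ$ is the whole locus of $Q$ which blows down to flat deformations of $X$. For $p\geq2$ it is in general only a part of that locus.

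\section{Preliminaries and notations}\label{s:prel}

\subsection{Notations regarding a resolution}
Let $\phi:\tX\to X$ be a resolution and $E=\cup_vE_v$ its exceptional curve. The lattice $L=H_2(\tX,\Z)$ has basis $\{E_v\}_v$ and is negative definite. The non--zero effective cycles form $L_{>0}$. The rational cycle $Z_K$ is defined by $(Z_K,E_v)=E_v^2+2-2h^1(\cO_{E_v})$. One has $\chi(l)=\chi(\cO_l)$ for $l>0$, and
\begin{equation}\label{eq:add}
\chi(l+l')=\chi(l)+\chi(l')-(l,l'),\qquad \kappa(l+l')=\kappa(l)+\kappa(l')-(l,l').
\end{equation}
A resolution is {\it good} if the $E_v$ are smooth and $E$ has normal crossings.

We use the same notation on any smooth 1--convex surface $\tY$, whose exceptional curve may be empty or disconnected. Coherent sheaves on $\tY$ have $H^2=0$, and $h^1(\cO_{\tY})$ is the sum of the geometric genera of the contracted points. For an effective compact divisor $D$, the sequence $0\to\cO(-D)\to\cO\to\cO_D\to0$ gives
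\begin{equation}\label{eq:colength}
\dim H^0(\cO_{\tY})/H^0(\cO_{\tY}(-D))=\chi(D)+h^1(\cO_{\tY})-h^1(\cO_{\tY}(-D)).
\end{equation}

\subsection{The function $\kappa$}

\begin{lemma}\label{lem:normal}
For a compact divisor $D>0$ on $\tY$ one has $h^0(\cO_D(D))=0$ and $h^1(\cO_D(D))=\kappa(D)$. In particular $\kappa(D)\geq0$.
\end{lemma}

\begin{proof}
Suppose that $s\neq0$ is a section. Choose a maximal cycle $0\leq D'<D$ on which $s$ vanishes, and set $G=D-D'$. Then $s$ comes from a section of $\cO_G(G)$ whose restriction to each irreducible component of $G$ is non--zero. Hence $G^2\geq0$, which is impossible. The value of $h^1$ follows from $\chi(\cO_D(D))=\chi(D)+D^2=-\kappa(D)$.
\end{proof}

\begin{lemma}\label{lem:finite}
(a) Contracting a $(-1)$--curve does not increase $\kappa(\tX)$.

(b) On the minimal resolution $\kappa(l)\geq1$ for all $l>0$.

(c) For each $N$, only finitely many minimal good resolution graphs have $\kappa(X,o)\leq N$.
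\end{lemma}

\begin{proof}
(a) Let $F$ be the $(-1)$--curve, so $\kappa(F)=0$. If $C$ is another curve and $m=(C,F)$, then the value of $\kappa$ on the image of $C$ is $\kappa(C+mF)=\kappa(C)-m(m+1)/2$.

(b) Here $(Z_K,l)\leq0$, so $2\kappa(l)=-l^2-(Z_K,l)>0$.

(c) By (b) the minimal resolution has at most $N$ curves. They satisfy $p_a(E_v)\leq N$ and $-E_v^2\leq N+1$, and $(E_v,E_w)^2<E_v^2E_w^2$ for $v\neq w$. Therefore the sum of the delta invariants of the singular points of $E$ is bounded. Plane curve germs with bounded delta invariant have finitely many embedded topological types, and the claim follows.
\end{proof}

The members of a configuration $\cC$ are linearly independent. Indeed, a relation can be written as $u:=\sum a_iC_i=\sum b_jC_j$, with positive coefficients and disjoint index sets. Then $u^2\geq0$, so $u=0$ and both index sets are empty. Hence $\cC$ is the unique basis of the free monoid $\N\cC$. Since $\{l\in L:\chi(l)\leq1\}$ is finite, so is the set of configurations.

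\section{Deformations of the resolution}\label{s:def}

\subsection{Laufer's results}\label{ss:Laufer}
We use the following known facts. The construction and part (b) are due to Laufer \cite{La79,La80}. For the general properties of 1--convex maps see \cite{KS71,Ri76}, and for (d) see also \cite{Wa76}.

\begin{theorem}\label{th:La}
For a suitable strictly pseudoconvex representative $\tX$ there is a holomorphic submersion $\lambda:\cX\to Q$ onto a ball, with $\lambda^{-1}(0)=\tX$, which has the following properties.

(a) The map $\lambda$ is 1--convex and $C^\infty$--trivial. The union $\cE$ of the exceptional curves $E_q$ of the fibres $\tX_q$ is analytic, and proper over $Q$.

(b) The Kodaira--Spencer map $\rho_q:T_qQ\to H^1(\tX_q,\Theta_{\tX_q})$ is bijective for $q=0$ and surjective for all $q$. At each $q$ the family is a complete deformation of the germ of $\tX_q$ along $E_q$.

(c) After any base change $T\to Q$, for every coherent sheaf on $\cX_T$ the direct image $R^1\lambda_*$ is coherent, and $R^i\lambda_*=0$ for $i\geq2$.

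(d) If $T$ is reduced and $h^1(\cO)$ is constant on the fibres over $T$, then their contractions form a flat family of normal surfaces over $T$.
\end{theorem}

We treat $Q$ and its subspaces as germs at $0$, and all codimensions are taken in $Q$.

By (c) the functor $R^1\lambda_*$ is right exact. Hence, for a line bundle $\cL$ on $\cX_T$ and a coherent sheaf $F$ on $T$,
\begin{equation}\label{eq:bc}
R^1\lambda_*(\cL\otimes\lambda^*F)=R^1\lambda_*\cL\otimes F .
\end{equation}
In particular $h^1(\cO_{\tX_q})\leq p_g$ for all small $q$.

\subsection{The general configuration along a subspace}

\begin{lemma}\label{lem:general}
Let $S\subset Q$ be an irreducible analytic germ. There are a configuration $\cC(S)$ and a smooth subset $S^\circ\subset S$, with nowhere dense analytic complement, such that $\cC_q=\cC(S)$ for all $q\in S^\circ$. Over a small ball $U\subset S^\circ$ the components of $E_q$ are the fibres of divisors $\fC_j\subset\cX_U$ which are flat over $U$.

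For a disc $(\Delta,0)\to(S,0)$ which maps $\Delta\setminus0$ into $S^\circ$, each of these components extends to a divisor of $\cX_\Delta$ which is proper and flat over $\Delta$.
\end{lemma}

\begin{proof}
Consider the irreducible components of $\cE\cap\lambda^{-1}(S)$ which dominate $S$, and their normalizations. They are proper over $S$. By generic flatness and generic smoothness we can choose $S^\circ$ so that over it their union has the reduced curves $E_q$ as fibres, and the normalizations form a smooth family which normalizes each $E_q$. This gives the divisors $\fC_j$. The set $\cC_q$ is locally constant on the connected manifold $S^\circ$, hence it is constant.

The classes of the components of $E_q$ are distinct, by negative definiteness. So the monodromy over $\Delta\setminus0$ does not permute these components. Each of them sweeps out a two--dimensional component of $\cE\times_Q\Delta$. This is a divisor in the smooth threefold $\cX_\Delta$, and it is proper and flat over $\Delta$. Its central fibre is an effective cycle on $E$. Hence $\cC(S)\subset L_{>0}$. The other two conditions on a configuration hold for any set of irreducible curves.
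\end{proof}

By induction on the dimension, $Q$ is the union of finitely many sets of the form $S^\circ$. We fix such a collection, and call its members {\it strata}. Each $B_{\cD}$ is a union of strata. Lemmas \ref{lem:normal} and \ref{lem:finite}(a) give
\begin{equation}\label{eq:sum}
\sum_{y\in\Sing X_q}\kappa(X_q,y)\leq\kappa(\cC_q).
\end{equation}

\subsection{The equations of $B_{\cD}$}
For $D\in L_{>0}$ we write $B_D=B_{\{D\}}$. For $q\in B_D$ let $D_q$ be the compact effective divisor of $\tX_q$ with class $D$. It is unique, since the members of $\cC_q$ are independent.

\begin{lemma}\label{lem:Douady}
The germ $B_D$ is the support of a closed subspace $H_D\subset Q$, which contains $0$ and is defined by $\kappa(D)$ equations. The divisors $D_q$ form a flat family over $H_D$.
\end{lemma}

\begin{proof}
Let $H_D$ be the germ at $D\subset\tX$ of the relative Douady space of $\lambda$ \cite{Po69}. Its relative tangent space is $H^0(\cO_D(D))$, and the obstructions lie in $H^1(\cO_D(D))$, cf.\ \cite[I.2]{Ko96}. By Lemma \ref{lem:normal} the map $H_D\to Q$ is a closed embedding whose ideal has at most $\kappa(D)$ generators. Clearly $H_D\subset B_D$.

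Suppose that a stratum $S^\circ\subset B_D$ has $S\not\subset H_D$. Choose a disc $(\Delta,0)\to(S,0)$ which maps $\Delta\setminus0$ into $S^\circ\setminus H_D$. By Lemma \ref{lem:general} the divisors $D_q$ extend to a proper flat family over $\Delta$. Its central fibre has class $D$, so it equals $D$. Thus the disc maps into $H_D$, a contradiction.
\end{proof}

Hence $B_{\cD}$ is the support of $H_{\cD}:=\cap_{D\in\cD}H_D$, which is defined by $\kappa(\cD)$ equations.

\begin{lemma}\label{lem:smooth}
If $q\in B_{\cD}$ and the divisor $\sum_{D\in\cD}D_q$ is reduced, then $H_{\cD}$ is smooth at $q$, of codimension $\kappa(\cD)$.
\end{lemma}

\begin{proof}
The natural map $\Theta_{\tX_q}\to\oplus_D\cO_{D_q}(D_q)$ has a cokernel with finite support. Since $H^2=0$, it is onto on $H^1$. The tangent space of $H_{\cD}$ lies in the kernel of the resulting surjection $T_qQ\to\oplus_DH^1(\cO_{D_q}(D_q))$. So it has codimension at least $\kappa(\cD)$, which is the number of equations.
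\end{proof}

\subsection{Extension of sections}\label{ss:ext}
Let $x_1,\ldots,x_n$ be generators of the maximal ideal $\fm$ of $(X,o)$. Let $Z$ be either $0$, or a cycle with $\fm\cO_{\tX}=\cO_{\tX}(-Z)$. We set $H=Q$ in the first case and $H=H_Z$ in the second. Let $\cL\subset\cO_{\cX_H}$ be the invertible ideal of the universal divisor $\{Z_q\}_q$; for $Z=0$ it is the structure sheaf. Write $\cL_q$ for its restriction to $\tX_q$, and $h:=h^1(\cL_0)$.

\begin{proposition}\label{prop:ext}
The set $\{q\in H: h^1(\cL_q)=h\}$ is defined in $H$ by $nh$ equations. If $T$ is a reduced germ contained in this set, then $R^1\lambda_*(\cL|_{\cX_T})$ is free of rank $h$, and every section of $\cL_0$ extends to $\cX_T$.
\end{proposition}

\begin{proof}
Let $\fn$ be the maximal ideal of $\cO_{H,0}$, and $N=(R^1\lambda_*\cL)_0$. Let $I\subset\fn$ be generated by the entries of a minimal presentation matrix of $N$. By (\ref{eq:bc}) the set in question is the zero set of $I$, and $N_T:=N\otimes\cO_{T,0}$ is free of rank $h$. If $\fn_T$ is the maximal ideal of $\cO_{T,0}$, then $N_T\otimes\fn_T\to N_T$ is injective. By (\ref{eq:bc}) and the long exact sequence, sections extend. It remains to show that $I$ has at most $nh$ generators.

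For an Artinian quotient $A$ of $\cO_{H,0}$ write $\cL_A=\cL\otimes A$, so that $H^1(\cL_A)=N\otimes A$. We claim that
\begin{equation}\label{eq:lift}
IA=0\quad\Longleftrightarrow\quad H^0(\cL_A)\to H^0(\cL_0)\ \text{is onto}.
\end{equation}
The left side says that $H^1(\cL_A)$ has length $h\cdot\dim A$. A composition series of $A$ filters $\cL_A$, with $\dim A$ quotients isomorphic to $\cL_0$. So the left side says that all connecting maps of this filtration vanish. This implies the right side. Conversely, if all sections of $\cL_0$ lift to $\cL_A$, then multiplying the lifts by elements of $A$ shows that all connecting maps vanish.

Take $k\gg0$, and set $A'=\cO_{H,0}/(\fn I+\fn^k)$, $J=IA'$ and $A=A'/J$. By the Artin--Rees lemma $J\simeq I/\fn I$. By (\ref{eq:lift}) each $x_i$ lifts to $\cL_A$. The obstruction to lifting it further to $\cL_{A'}$ lies in $H^1(\cL_0)\otimes J$, so it has $h$ coordinates in $J$. Let $J'\subset J$ be the span of these $nh$ coordinates. Over $A''=A'/J'$ the $x_i$ lift to sections $\xi_i$ of $\cL_{A''}$.

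Near $E$, a section of $\cL_0$ has the form $\sum_ix_ig_i(x)$ with convergent series $g_i$, plus a constant if $Z=0$. The expression $\sum_i\xi_ig_i(\xi)$ provides a lift of it near $E$. This suffices, because the groups $H^1$ which contain the obstructions are stalks at $o$ of sheaves $R^1\phi_*$. By (\ref{eq:lift}) we get $IA''=0$. Hence $J'=J$, and $\dim I/\fn I\leq nh$.
\end{proof}

\section{An inequality for numerically connected cycles}\label{s:ineq}

\subsection{}
The next statement is purely combinatorial. It will give part (III) of Theorem B. The idea is to split a cycle into two almost equal halves.

\begin{proposition}\label{prop:ineq}
Let $\cC=\{C_j\}_j$ be a configuration, and let $D=\sum_jd_jC_j$, with integers $d_j\geq1$, be numerically connected. Assume that $\cC\neq\{D\}$, and set $\epsilon:=\kappa(\cC)-\kappa(D)$.

(a) If $p_a(D)\leq3$ then $\epsilon\geq1$.

(b) If $p_a(D)\leq2$ and some $d_j\geq2$, then $\epsilon\geq2$.
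\end{proposition}

\begin{proof}
Consider the graph with vertices $j$ and with $m_{ij}=(C_i,C_j)$ edges between $i\neq j$. It is connected, since $D$ is numerically connected. Let $m$ be its number of edges. Set $F=\sum_jC_j$ and $k_j=-(C_j,F)$. For $u=\sum_ju_jC_j$ one has
\begin{equation}\label{eq:form}
-u^2=\sum_jk_ju_j^2+\sum_{i<j}m_{ij}(u_i-u_j)^2 .
\end{equation}
By (\ref{eq:add}), adding an adjacent vertex to a set of vertices does not decrease the arithmetic genus of their sum. In particular $p_a(F)\geq0$.

Let $T$ run over the connected components of the full subgraph $\{j: d_j\ \text{is even}\}$. We identify $T$ with $\sum_{j\in T}C_j$, and put $k_T=\sum_{j\in T}k_j$. Define $u$ by
$$u_j=\begin{cases}1&\text{if $d_j$ is odd},\\
0&\text{if $j\in T$ and $k_T\geq0$},\\
2&\text{if $j\in T$ and $k_T<0$}.\end{cases}$$
Then $l=(D+u)/2$ and $l'=(D-u)/2$ are integral, $l>0$, $l'\geq0$, and $D^2=u^2+4(l,l')$. Each edge contributes at most $1$ to the last sum in (\ref{eq:form}). Therefore
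$$\eta:=\sum_jk_j+m+u^2\ \geq\ \sum_{k_T\geq0}k_T-3\sum_{k_T<0}k_T\ \geq\ 0 .$$
We have $\kappa(\cC)=\kappa(F)+m=\sum_jk_j+m-\chi(F)$ and $\kappa(D)=-D^2-\chi(D)$. Hence
\begin{equation}\label{eq:eps}
\epsilon=\eta+4(l,l')+p_a(F)-p_a(D).
\end{equation}

If $l'>0$, then $(l,l')\geq1$, so $\epsilon\geq4-p_a(D)$. Both claims follow.

If $D=F$, then $\epsilon=m\geq1$.

In the remaining case $D=u=F+\sum_TT$, there is at least one $T$, and all $k_T$ are negative. By (\ref{eq:add}),
$$p_a(D)=p_a(F)+\sum_T\big(p_a(T)-1-k_T\big).$$
Each summand is at least $p_a(T)$, and $p_a(F)\geq p_a(T)\geq0$. So $2p_a(T)\leq p_a(D)\leq3$, that is, $p_a(T)\leq1$. Now (\ref{eq:eps}) gives $\epsilon\geq\sum_T(1-p_a(T)-2k_T)\geq2$.
\end{proof}

\section{The dimension of the loci of effective cycles}\label{s:dim}

\subsection{The setup}
Lemma \ref{lem:Douady} bounds codimensions from above. The following theorem is the matching lower bound.

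\begin{theorem}\label{th:codim}
For every irreducible analytic germ $S\subset Q$ one has $\codim S\geq\kappa(\cC(S))$. If equality holds, then for general $q\in S$ the curve $E_q$ has smooth components and normal crossings.
\end{theorem}

\subsection{The proof in short}
A tangent direction of $S$ at a general point $q$ preserves every component $C$ of $E_q$. This imposes $h^1(\cO_C(C))=\kappa(C)$ linear conditions for each $C$. The conditions are independent, because $E_q$ is reduced and $\tX_q$ has no $H^2$. A persistent point which is not a normal crossing of smooth components imposes one more condition. The whole computation takes place on $\tX_q$, so the non--reduced limits of the curves on $\tX$ play no role.

\subsection{The detailed proof of Theorem \ref{th:codim}}
Take $U\subset S^\circ$ and the divisors $\fC_j$ as in Lemma \ref{lem:general}, with local equations $F_j$. Fix $q\in U$, and let $C_j$ be the fibre of $\fC_j$ over $q$. Set $\cN=\oplus_j\cO_{C_j}(C_j)$. By Lemma \ref{lem:normal}, $h^0(\cN)=0$ and $h^1(\cN)=\kappa(\cC(S))$.

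The map $\Theta_{\tX_q}\to\cN$ sends $\theta$ to $(\theta(F_j)|_{C_j})_j$. Its cokernel has finite support. Hence, for every coherent subsheaf $\cN'\subset\cN$ which contains its image, the composition
\begin{equation}\label{eq:onto}
T_qQ\stackrel{\rho_q}{\longrightarrow}H^1(\Theta_{\tX_q})\longrightarrow H^1(\cN')
\end{equation}
is onto.

Let $\tau\in T_qS$. On an open cover of $\tX_q$ choose sections $\theta_\alpha$ of $\Theta_{\cX_U}|_{\tX_q}$ which lift $\tau$. The cocycle $\theta_\alpha-\theta_\beta$ represents $\rho_q(\tau)$. Its image in $\cN$ is the coboundary of the cochain $\nu_\alpha=(\theta_\alpha(F_j)|_{C_j})_j$. So for $\cN'=\cN$ the map (\ref{eq:onto}) kills $T_qS$. This proves the inequality.

Let $\Sigma\subset\cX_U$ be the set of points $x$ at which the fibrewise differentials of those $F_j$ that vanish at $x$ are linearly dependent. It is analytic and finite over $U$. If it does not map onto $U$, then the general $E_q$ has the asserted form.

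Otherwise, after replacing $U$ by a smaller ball, there is a section $\sigma:U\to\Sigma$ along which the set $J$ of indices with $\sigma(q)\in\fC_j$ is constant. Take $q$ in this ball and put $x=\sigma(q)$. The map $(dF_j)_{j\in J}:T_x\tX_q\to\C^J$ is not onto. Let $\cN'\subsetneq\cN$ consist of the sections whose value at $x$ lies in its image. Since $h^0(\cN)=0$, we have $h^1(\cN')>h^1(\cN)$.

The vector $\theta_\alpha(x)-d\sigma(\tau)$ is tangent to $\tX_q$, and $d\sigma(\tau)$ kills $F_j$ for $j\in J$. So $\nu_\alpha$ is a cochain in $\cN'$. Thus (\ref{eq:onto}) kills $T_qS$ for this $\cN'$ too, and $\codim S>\kappa(\cC(S))$. \qed

\subsection{The proof of Theorem B}
(I) Analyticity is Lemma \ref{lem:Douady}. If $S$ is a component of $B_{\cD}$, then $\cD\subset\N\cC(S)$. So $\codim S\geq\gamma(\cD)$ by Theorem \ref{th:codim}. Conversely, let $\cC$ realize the minimum $\gamma(\cD)$. Then $0\in B_{\cC}\subset B_{\cD}$, and $B_{\cC}$ is defined by $\kappa(\cC)=\gamma(\cD)$ equations.

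\vspace{1mm}

(II) Assume (a), and let $S$ be a component of $B_{\cD}$. Then
$$\kappa(\cC(S))\leq\codim S\leq\kappa(\cD).$$
Tightness forces $\cC(S)=\cD$, which proves (b). Both inequalities are equalities, so $H_{\cD}$ is a complete intersection, and Theorem \ref{th:codim} gives the normal crossings. By Lemma \ref{lem:smooth} the space $H_{\cD}$ is generically reduced, hence reduced.

Assume (b). By Lemma \ref{lem:smooth}, $B_{\cD}$ has pure codimension $\kappa(\cD)$. Let $\cC$ be a configuration with $\cD\subset\N\cC$ and $\kappa(\cC)\leq\kappa(\cD)$. A component of $B_{\cC}$ lies in $B_{\cD}$ and has codimension at most $\kappa(\cD)$. So it is a component of $B_{\cD}$, and (b) gives $\cC\subset\N\cD$. Hence $\N\cC=\N\cD$, and $\cC=\cD$.

\vspace{1mm}

(III) If $0<l<D$, then some $E_v\leq D-l$ has $(l,E_v)\geq1$, and so $\chi(l+E_v)\leq\chi(l)$. Starting from one component of $D$ we get $\chi(D)\leq1$. Thus $\{D\}$ is a configuration. Let $\cC$ be a configuration with $D\in\N\cC$. By Lemma \ref{lem:finite}(b), discarding a member which does not occur in $D$ decreases $\kappa(\cC)$. Tightness now follows from Proposition \ref{prop:ineq}(a).

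Let $p_a(D)\leq2$. By Proposition \ref{prop:ineq}(b) and Theorem \ref{th:codim}, the strata over which $D_q$ is not reduced have codimension at least two in $B_D$. Elsewhere $H_D$ is smooth by Lemma \ref{lem:smooth}. A complete intersection which is smooth in codimension one is normal. \qed

\begin{corollary}
Let $\tX$ be the minimal resolution of a rational singularity. The irreducible components of the discriminant $\{q:E_q\neq\emptyset\}$ are the loci $B_D$ with $D>0$ and $\chi(D)=1$. They are distinct normal complete intersections, of codimension $-D^2-1$.
\end{corollary}

\begin{proof}
Here $\chi\geq1$ on $L_{>0}$. So these loci cover the discriminant, and each such $D$ is numerically connected by (\ref{eq:add}). Apply (II) and (III). No $B_D$ lies in another $B_{D'}$, since this would give $D'\in\N D$.
\end{proof}

This should be compared with the results of \cite{Wa79,Ka83} on the same discriminant.

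\section{Applications. Boundedness and generic singularities}\label{s:appli}

\subsection{}
We now prove Theorem A. In each construction we find an irreducible germ $S\subset Q$ on which $h^1(\cO_{\tX_q})=p_g$, and we take a disc through $0$ whose other points lie in $S^\circ$. (If $S$ is a point, the disc is constant.) By Theorem \ref{th:La}(d) this gives a simultaneous deformation. By (\ref{eq:sum}) and Theorem \ref{th:codim}, for $t\neq0$ it satisfies
\begin{equation}\label{eq:main}
\sum_{y\in\Sing X_t}\kappa(X_t,y)\leq\codim S .
\end{equation}

\subsection{Deformations with constant total genus}
Apply Proposition \ref{prop:ext} with $Z=0$. The set $R=\{q:h^1(\cO_{\tX_q})=p_g\}$ is defined by $np_g$ equations. So each of its components has codimension at most $np_g$, and (\ref{eq:main}) proves {\bf part (a)}.

\begin{remark}
Let $(X,o)$ be simple elliptic of degree $d\geq3$. Then $n=d$, $p_g=1$ and $\kappa(X,o)=d$. On the minimal resolution the only non--empty configuration is $\{E\}$. So $\cC_q=\{E\}$ for all $q\in R$, and equality holds in (a).
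\end{remark}

\subsection{Deformations with constant multiplicity}\label{ss:mult}
Choose the resolution so that $\fm\cO_{\tX}=\cO_{\tX}(-Z)$ for a cycle $Z$; then $e=-Z^2$. We use the notation of \ref{ss:ext}. A general linear combination of the $x_i$ defines a map $\cO_{\tX}\to\cL_0$ whose cokernel is supported on a Stein curve. Hence $h\leq p_g$. By (\ref{eq:colength}),
\begin{equation}\label{eq:one}
1=\chi(Z)+p_g-h,\qquad\text{so}\qquad\kappa(Z)=e-1+p_g-h .
\end{equation}

Let $T$ be an irreducible component of $\{q\in B_Z:h^1(\cL_q)=h\}$. By Lemma \ref{lem:Douady} and Proposition \ref{prop:ext}, $\codim T\leq\kappa(Z)+nh$. For $q\in T$ the colength of $H^0(\cL_q)$ in $H^0(\cO_{\tX_q})$ is at least $1$. By (\ref{eq:colength}) and (\ref{eq:one}) it equals $1+h^1(\cO_{\tX_q})-p_g$. Since $h^1(\cO_{\tX_q})\leq p_g$, we conclude that $h^1(\cO_{\tX_q})=p_g$, and that $H^0(\cL_q)$ is the maximal ideal of a point $y_q\in X_q$.

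Extend the $x_i$ to sections $\xi_i$ of $\cL$ over $T$. They generate $\cL$ near $E$, hence near $E_q$ for small $q$. So the maximal ideal of $y_q$ generates $\cO(-Z_q)$, and $(X_q,y_q)$ has multiplicity $-Z^2=e$. Moreover the $\xi_i$ embed the germ of the flat family $\{X_q\}_{q\in T}$ into $\C^n\times T$, because they embed its central fibre. In this embedding $y_q$ is the zero section.

It remains to keep the whole genus at $y_q$. Multiplication by $\xi_i$ is an endomorphism of the free $\cO_T$--module $R^1\lambda_*\cL$ of rank $h$, and it is nilpotent at $q=0$. We impose the vanishing of the $h$ non--leading coefficients of its characteristic polynomial, for each $i$. Let $S$ be a component of the resulting germ. For $q\in S$ let $y\neq y_q$ be a singular point of $X_q$. The stalk at $y$ of the first direct image of $\cO_{\tX_q}$ is a direct summand of $H^1(\cL_q)$. Some $\xi_i$ is a unit at $y$, so it acts on this summand both invertibly and nilpotently. Hence $y$ is rational, and $p_g(X_q,y_q)=p_g$. Finally,
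$$\codim S\leq\kappa(Z)+2nh=e-1+p_g+(2n-1)h\leq e-1+2np_g .$$
By (\ref{eq:main}) this proves {\bf part (b)}.

\subsection{The Hilbert--Samuel function}
Cohen--Macaulay local rings of given dimension and multiplicity have only finitely many Hilbert--Samuel functions \cite{ST97}. So there is an integer $k$, depending only on $e$, such that in dimension two and multiplicity $e$ this function is determined by the quotient modulo $\fm^{k+1}$.

We have $n\leq e+1$ by \cite{Ab67}. Let $r$ be the minimal number of equations of $(X,o)\subset\C^n$. It does not change when we cut by two general linear forms. The resulting algebra has length $e$, and $r$ is the dimension of its first Koszul homology. Hence $r\leq ne$.

Take $S$ as in \ref{ss:mult}. By flatness, the family over $S$ is defined in $\C^n\times S$ by $r$ equations. We require that their Taylor coefficients of order at most $k$ along the zero section equal their values at $q=0$. Let $S'$ be a component of the resulting germ. Then $\cO_{X_q,y_q}/\fm^{k+1}\simeq\cO_{X,o}/\fm^{k+1}$ for $q\in S'$. So the Hilbert--Samuel function is constant on $S'$, and
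$$\codim S'\leq e-1+2(e+1)p_g+e(e+1)\binom{e+1+k}{k}.$$
The right side depends only on $p_g$ and $e$. Now (\ref{eq:main}) and Lemma \ref{lem:finite}(c) prove {\bf part (c)}.

\subsection{The versal base space}
Let $s$ be a general point of an irreducible component of the reduced versal base space of $(X,o)$, and let $Y$ be the fibre over $s$. Near $s$ the reduced base is smooth, and the family has a simultaneous good resolution with constant graph. So the sum of $\kappa$ over the singular points of a fibre is constant near $s$.

By openness of versality \cite{Bi80}, the family is complete at $s$ for the multigerm of $Y$ along its singular points. Deform one germ $(Y,y)$ as in part (a), and deform the others trivially. This deformation is induced by a disc in the base through $s$, so the sum of $\kappa$ does not change. Hence $\kappa(Y,y)\leq\edim(Y,y)\cdot p_g(Y,y)$. This proves {\bf part (d)}.

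\subsection{Singularities of minimal genus}\label{ss:min}
From now on $p_g=p_a(X,o)=p\geq1$. We claim that
\begin{equation}\label{eq:R0}
R^\circ=\bigcup_{W\in\cM}B_W\ \subset\ R .
\end{equation}
If $X_q$ has a point of arithmetic genus $p$, then some $W\in\cM$ is effective on $\tX_q$. Conversely, let $q\in B_W$ with $W\in\cM$. Then
$$p\ \geq\ h^1(\cO_{\tX_q})\ \geq\ h^1(\cO_{W_q})\ =\ h^0(\cO_{W_q})-1+p .$$
So $h^0(\cO_{W_q})=1$ and $q\in R$. In particular $W_q$ is connected, and it contracts to a point with $p_a=p_g=p$. This proves (\ref{eq:R0}). Theorem B(I) now gives $\codim R^\circ=\min_{W\in\cM}\gamma(\{W\})=\gamma_{\cM}$, which is {\bf part (e)}.

Combining (\ref{eq:R0}) with Theorem B(II), we get a purely topological criterion for adjacency.

\begin{corollary}\label{cor:adj}
Assume that $p_g=p_a(X,o)\geq 1$. Let $\cD$ be a tight configuration such that $\N\cD$ meets $\cM$. Then $(X,o)$ has a simultaneous deformation whose general fibre has a good resolution with one smooth curve of genus $p_a(D)$ for each $D\in\cD$, and with the intersection matrix of $\cD$.
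\end{corollary}

Assume that $p\leq2$, and let $W$ be a minimal element of $\cM$ on the minimal resolution. If $W=l+l'$ with $l,l'>0$, then
$$(l,l')=\chi(l)+\chi(l')-\chi(W)\geq2(2-p)-(1-p)=3-p\geq1 .$$
So $W$ is numerically connected, and $\{W\}$ is tight by Theorem B(III). Corollary \ref{cor:adj} gives the first assertion of {\bf part (g)}. The second is Example \ref{ex:star}(b) below.

\subsection{The generic analytic structure}\label{ss:gen}
Let $\tX$ be the minimal good resolution, with graph $\Gamma$, and set $B_\Gamma:=B_{\{E_v\}_v}$. By Lemma \ref{lem:smooth} it is smooth of codimension $\kappa(\tX)$. It is the base of a complete deformation with fixed graph. In the spirit of \cite{NN}, a property holds for the {\it generic analytic structure} if it holds for $\tX_q$ whenever $q\in B_\Gamma$ avoids a countable union of proper analytic subsets. Since $B_\Gamma\subset R^\circ$, we have $\gamma_{\cM}\leq\kappa(\tX)$.

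Assume that $\gamma_{\cM}<\kappa(\tX)$, and let $S$ be a component of $R^\circ$ of codimension $\gamma_{\cM}$. Since $\kappa(\cC(S))\geq\gamma_{\cM}$, equality holds in Theorem \ref{th:codim}. So for general $q\in S$ the surface $\tX_q$ is a good resolution of $X_q$, and $\kappa(\cC_q)<\kappa(\tX)$. By Lemma \ref{lem:finite}(a), the point of genus $p$ of $X_q$ cannot have $\Gamma$ as its minimal good graph.

Assume that $\gamma_{\cM}=\kappa(\tX)$. Then $B_\Gamma$ is an irreducible component of $R^\circ$. Let $q\in B_\Gamma$ lie on no other component. By Theorem \ref{th:La}(b) every deformation of $\tX_q$ is induced from $(Q,q)$. If all its fibres contract to surfaces with a point of arithmetic genus $p$, then its base maps into $R^\circ$, hence into $B_\Gamma$. This proves {\bf part (f)}.

\begin{example}\label{ex:star}
Let $C$ be a smooth curve of genus $g$ with $C^2=-b$. Attach to it $\nu$ disjoint rational $(-2)$--curves $E_1,\ldots,E_\nu$, where $b\leq\nu<2b$. Put $E_I=\sum_{i\in I}E_i$ and $D=2C+\sum_iE_i$, so that $p_a(D)=2g-1+\nu-b$. With $c=b+g-1$ one has
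$$\kappa(E_I)=\chi(E_I)=|I|,\qquad\kappa(C+E_I)=c,\qquad\kappa(2C+E_I)=2c+b-|I| .$$
Let $\cC$ be a configuration with $D\in\N\cC$, all of whose members occur in $D$. There are three possibilities.
\begin{itemize}
\item $\cC=\{C,E_1,\ldots,E_\nu\}$, and $\kappa(\cC)=c+\nu$.
\item $\cC$ has two members of the form $C+E_I$, and $\kappa(\cC)\geq2c$.
\item $\cC$ has a member $2C+E_I$, and $\kappa(\cC)\geq2c+b-\nu$, with equality only for $\cC=\{D\}$.
\end{itemize}

(a) Let $g=0$ and $\nu>b$. Then $\{D\}$ is tight. So for every analytic structure the non--reduced cycle $D$ lifts to a smooth curve of genus $\nu-b-1$. Thus tight cycles occur in all genera, even on trees of rational curves.

(b) Let $g=2$ and $\nu=b\geq3$. Then
$$\chi\Big(mC+\sum_ik_iE_i\Big)=-m+\sum_i\Big[\binom{m-k_i}{2}+\binom{k_i}{2}\Big].$$
Each bracket is at least $\max\{0,m-2\}$. Hence $p_a(X,o)=3$ and $\cM=\{D\}$. The list above gives $\gamma_{\cM}=2\nu+1=\kappa(\tX)$.

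This graph supports $p_g=3$. Indeed, let $P_i=C\cap E_i$. Take the weighted homogeneous structure in which $C$ has conormal bundle $A(\sum_iP_i)$, with $A$ non--trivial of degree zero. Pinkham's formula \cite{Pi77} gives
$$p_g=\sum_{k\geq0}h^1\Big(C,A^{k}\big(\lfloor k/2\rfloor\textstyle\sum_iP_i\big)\Big)=2+1 .$$
By (\ref{eq:R0}) the same value holds along $B_\Gamma$. By part (f), for the generic structure every deformation of the resolution which retains a point of arithmetic genus three keeps all $\nu+1$ curves. So the conclusion of (g) fails for $p=3$. Moreover, for such deformations the genus alone does not bound the number of curves.

(c) Let $g=b=\nu=1$. This is the graph of $x^2+y^3+z^{12}=0$. The configuration $\{C,C+E_1\}$ has $\kappa=2=\kappa(\tX)$, so it is not tight. Nevertheless it occurs. The Gorenstein family $x^2+y^3+z^6(z-t)^6=0$ has constant $Z_K^2=-2$, so it has a simultaneous resolution after base change \cite{La83}. Its general fibre has two simple elliptic points of degree one, and $C$ and $C+E_1$ are the only positive classes of square $-1$.
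\end{example}

\end{document}
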